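\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Open Problem}
\newcommand{\pp}{\noindent{\em Proof. }}
\newcommand{\bx}{\hfill$\Box$\medskip}
\newcommand{\df}{\mathrm{def}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}

\title{Groups of Intermediate Growth with Large Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a finitely generated group of intermediate growth in which, for every $\ve>0$ and a suitable finite symmetric generating set, infinitely many balls have all but an $\ve$-fraction of their elements on the boundary sphere. Thus the balls in a group of subexponential growth need not form a F\o lner sequence, and the ratio of consecutive values of the growth function need not converge. This settles in the negative the subexponential case of Greenleaf's localization conjecture.

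\medskip
\noindent\emph{Key words:} growth, F\o lner sequence, sphere, permutational wreath product, deficit

\noindent\emph{MSC:} 20F69, 20E22, 20E08, 43A07
\end{abstract}

\tableofcontents

\section*{Introduction}\addcontentsline{toc}{section}{Introduction}

Suppose that a group $G$ is generated by a finite symmetric set $S$ containing $1$. Then $S^n$ is the ball of radius $n$, and $b(n)=\# S^n$ is the growth function. The growth is \emph{subexponential} if $b(n)^{1/n}\to 1$. It is \emph{intermediate} if, in addition, $b$ is not bounded by a polynomial. The balls form a \emph{F\o lner sequence} precisely when
\begin{equation}\label{e0}
\lim_{n\to\infty}\frac{b(n+1)}{b(n)}=1,
\end{equation}
that is, when spheres are negligible in comparison with balls. Clearly, (\ref{e0}) implies subexponential growth. In the other direction, subexponential growth gives (\ref{e0}) along a subsequence, which is the usual proof that such groups are amenable. The question is whether passing to a subsequence is necessary.

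Greenleaf \cite[p.~69]{Gre} conjectured in 1969 that the powers of a compact generating set of an amenable group form a F\o lner sequence. Amenable groups of exponential growth have to be excluded. The conjecture was proved for abelian groups by Emerson and Greenleaf \cite{EG}, for finitely generated nilpotent groups by Pansu \cite{P}, and for all compactly generated groups of polynomial growth by Breuillard \cite{Br} and Tessera \cite{T}; see also \cite{CM,BL} for estimates of the size of spheres. The case of subexponential growth is the first open question listed in \cite{T}. A version of it appears as Grigorchuk's Problem (G7) in \cite{BMS}. Tessera also gives graphs of polynomial growth with large spheres, but these are not vertex-transitive. To our knowledge, no group of subexponential growth violating (\ref{e0}) was known.

In this paper we construct one. In Theorem \ref{tMain} we obtain a residually finite group of intermediate growth, a generating set, a number $\alpha\in(0,1)$ and radii $n_k\to\infty$ such that
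$$
b(n_k-j)\le e^{-cj^{\alpha}}\,b(n_k)\qquad(1\le j<n_k),
$$
where $c>0$ does not depend on $j$ or $k$. Already $j=1$ contradicts (\ref{e0}). After a change of generators, the proportion of the ball lying on its boundary sphere can be made as close to $1$ as we wish, for infinitely many radii (Corollary \ref{c1}). It also follows that balls in a group of subexponential growth need not be equidistributed between the cosets of a subgroup of index two (Corollary \ref{c3}).

The plan of the construction has a parallel in the work of Bahturin and Olshanskii on actions of maximal growth \cite{BO}. They compare growth functions up to a shift of the argument, rather than up to rescaling, and control them at this precision by a single number, the \emph{deficit} of the core of a coset graph. Long pieces can be attached to the core at almost no cost in deficit. So infinitely many finiteness conditions can be imposed at a summable total cost, and the growth stays maximal. Our task is similar: we have to impose infinitely many conditions that slow the growth down, while keeping it fast at selected radii. We use no theorem of \cite{BO}, and our deficit is a different quantity, attached to words. It plays the same role. It gives the exact position of the selected radii, and we build long extremal words by inserting pieces that leave it unchanged.

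Our groups are permutational wreath products with finite lamp groups. The relation between the growth of such products and inverted orbits is due to Bartholdi and Erschler \cite{BE}. The slowing down rests on Grigorchuk's use of the Klein four-group \cite{Gri}, in a form close to the counting of traverses in \cite{N,BNZ}. Apart from Hall's marriage theorem, the proofs are self-contained.

Section \ref{s1} concerns words acting on a finite set and their deficits. In Section \ref{s2} we define two families of groups, each depending on the order $q$ of the lamp group. In Section \ref{s3} we estimate their growth functions in terms of one another; a full cycle of this recursion replaces $q$ by $q^2$. The errors in the logarithms of the growth functions do not depend on $q$, whereas the jump we follow has size comparable to $2^k\log q$ after $k$ cycles. This is the source of summability. Section \ref{s4} turns it into an induction.

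\section{Slow actions on finite sets}\label{s1}

\subsection{Words, passages and trips}

All actions are on the right. Given two groups $A$ and $F$, a \emph{word of length} $N\ge 0$ in $(A,F)$ is a sequence
$$
u=a_0\vp_1a_1\cdots\vp_Na_N,\qquad a_t\in A,\ \vp_t\in F.
$$
Identity letters are allowed, and nothing is cancelled. The numbers $1,\ldots,N$ are the \emph{steps} of $u$. If both groups act on a set, we say that a point $x$ \emph{is at} $x'$, or \emph{visits} $x'$, at step $t$ if $xa_0\vp_1\cdots\vp_{t-1}a_{t-1}=x'$.

\begin{definition}
A \emph{track} $(M,A,F;p,z)$ consists of a finite set $M$, subgroups $A,F\le\Sym(M)$ which together generate a transitive group, and two different points $p,z\in M$ fixed by $F$.
\end{definition}

Fix a word in $(A,F)$. The points of $M$, followed along the word, are called \emph{tokens}. The \emph{itinerary} of a token is the string in the letters $p,z$ that lists its visits to these two points in order. A \emph{passage} is an occurrence of $pz$ in an itinerary. A \emph{trip} is an interval $[s,t]$ such that $s<t$ are successive visits of some token to $p$, and this token visits $z$ between them. A trip is determined by its \emph{starting step} $s$, and also by its \emph{final step} $t$. We write $T(u)$ for the number of trips of $u$.

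\begin{lemma}\label{lSlow}
For every $\ve>0$ there are a track and a constant $c_0$ such that each word of length $N$ has at most $\ve N+c_0$ passages.
\end{lemma}

\pp First take $M=\{0,\ldots,7\}$, $p=0$, $z=7$, and
$$
A=\langle(0\,1),(2\,3),(4\,5),(6\,7)\rangle,\qquad F=\{1,\ (1\,2)(3\,4),\ (1\,2)(5\,6),\ (3\,4)(5\,6)\}.
$$
During a passage the token makes each of the moves $1\to2$, $3\to4$, $5\to6$. A letter of $F$ makes at most two such moves, and a letter of $A$ makes none. This proves the claim for $\ve=2/3$.

It remains to show that tracks $(M,A,F;p,z)$ and $(M',A',F';p',z')$ suitable for $\ve$ and $\ve'$ give one suitable for $\ve\ve'$. Let $A$ act on the first coordinate of $M\times M'$. Let $(\vp,\vp',a')\in F\times F'\times A'$ send $(x,x')$ to $(x\vp,x'h)$, where $h=\vp'$ if $x=p$, $h=a'$ if $x=z$, and $h=1$ otherwise. With the marked points $(p,p')$ and $(p,z')$, this is a track.

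Consider a word of length $N$, and let $k_x$ be the number of passages of $x\in M$ in the first track. The second coordinates of the tokens $(x,x')$ are moved by a word $u_x$ in $(A',F')$ whose steps correspond to the maximal runs of the letter $p$ in the itinerary of $x$. Its length is at most $k_x+1$. The itinerary of $(x,x')$ is that of $x'$ under $u_x$, with some letters repeated. So the number of passages is at most $\sum_x(\ve'(k_x+1)+c_0')\le\ve\ve'N+O(1)$.\bx

\begin{lemma}\label{lTrack}
There are a track and a positive integer $\Lambda$ such that the following hold for every word.
\begin{enumerate}
\item[\emph{(a)}] Each trip $[s,t]$ satisfies $t-s\ge\Lambda$.
\item[\emph{(b)}] Any $L\ge\Lambda$ consecutive integers include at most $L/20$ starting steps and at most $L/20$ final steps of trips.
\end{enumerate}
\end{lemma}

\pp Take a track $(M_0,A_0,F_0;p,z_0)$ from Lemma \ref{lSlow} with $\ve=1/40$, and let $\Lambda\ge40(c_0+\#M_0)$. Add new points $z_1,\ldots,z_{2\Lambda}$, and set $z=z_{2\Lambda}$ and
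$$
A=A_0\times\langle(z_1z_2)\cdots(z_{2\Lambda-1}z_{2\Lambda})\rangle,\qquad
F=F_0\times\langle(z_0z_1)\cdots(z_{2\Lambda-2}z_{2\Lambda-1})\rangle.
$$
It takes at least $2\Lambda$ letters to move from $z_0$ to $z$, which gives (a).

A word $u$ in $(A,F)$ projects to a word $u'$ in $(A_0,F_0)$. A token starting a trip moves as it would under $u'$ until its next visit to $z_0$. So a passage of $u'$ starts at the same step. Of the passages starting in an interval of $L$ integers, at most $L/40+c_0$ end in this interval, and at most one per token ends later. This proves (b) for starting steps. For final steps, apply it to the inverse word $a_N^{-1}\vp_N^{-1}\cdots a_0^{-1}$, whose trips are those of $u$ reversed.\bx

This track $(M,A,F;p,z)$ and the number $\Lambda$ are fixed from now on.

\subsection{Deficit of a word}

After $t$ steps, give a token status $0$ if it has not yet visited $p$. Otherwise give it status $2$ or $1$, according to whether or not it has visited $z$ since its last visit to $p$. The \emph{state} consists of all the statuses and the permutation $a_0\vp_1\cdots a_{t-1}\vp_t$ of $M$. The states that can occur are the vertices of a finite directed graph, with edges labeled by pairs $(a,\vp)$. Let $\kappa$ be the number of vertices. Give an edge weight $1$ if it brings a token of status $2$ to $p$, and weight $0$ otherwise. A word $u$ traces a path of weight $T(u)$.

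Let $f$ be the greatest ratio of weight to length of a closed path. It is attained on a simple cycle, so it is rational; let $\nu$ be its denominator. We define the \emph{deficit} of a path as $f$ times its length minus its weight. For a word of length $N$,
$$
\df(u)=fN-T(u).
$$
The deficit is additive, takes values in $\frac1\nu\Z$, and is nonnegative on closed paths. Deleting closed subpaths until fewer than $\kappa$ edges remain, we see that every path has deficit at least $-\kappa$. In particular,
\begin{equation}\label{eT}
T(u)\le fN+\kappa.
\end{equation}
By transitivity a token can make arbitrarily many trips, so $f>0$. By Lemma \ref{lTrack}(b), $f\le1/20$.

A \emph{neutral loop} of a word is a nonempty block of consecutive steps which traces a closed path of deficit zero.

\begin{definition}
A word of length $N$ is \emph{mixing} if it has two neutral loops, both avoiding the first $\Lambda$ and the last $\Lambda$ steps, such that every token visits $p$ at a step strictly between these loops. It is \emph{spacious} if, for every $i$, the $i$-th smallest starting step of a trip is greater than $2i$, and the $i$-th largest final step is at most $N-2i$.
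\end{definition}

By Lemma \ref{lTrack}(b), the last two inequalities hold automatically for starting steps $\ge\Lambda$ and for final steps $\le N+1-\Lambda$.

To \emph{pad} a word by $k$ is to insert $k$ steps made of identity letters just after $a_0$, and $k$ more just before $a_N$. Since $F$ fixes $p$ and $z$, padding merely shifts the trips by $k$. It increases the deficit by $2fk$ and preserves the mixing property. If $k$ is large enough, the padded word is spacious.

Mixing words exist. Indeed, go to a cycle $\gamma$ of deficit zero and run around it many times. Then append a block with trivial product in $\Sym(M)$ during which every token visits $p$. Finally, repeat the letters of $\gamma$ many times. After the first of these repetitions, the tokens that visit $p$ during $\gamma$ have regained their former statuses, and the other statuses no longer change. So the second repetition is a neutral loop.

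We may therefore define
$$
\delta=\min\{\df(u)\mid u\mbox{ is mixing and spacious}\}.
$$

\begin{lemma}\label{lMix}
There is an integer $\Lambda_0$ with the following property. If a word $u$ of length $N$ has $\df(u)<\delta$, and every token visits $p$ at some step $t$ with $\Lambda_0<t\le N-\Lambda_0$, then $u$ is mixing.
\end{lemma}

\pp Deleting disjoint closed subpaths leaves a path, so the sum of their deficits is less than $\delta+\kappa$. Hence one of any $\nu(\delta+\kappa)+1$ disjoint closed subpaths is neutral. Any $\kappa$ consecutive steps contain a closed subpath. So we can take $\Lambda_0=\Lambda+\kappa(\nu(\delta+\kappa)+1)$.\bx

\subsection{Words of least deficit}

If a token visits $p$ exactly at the steps $t_1<\cdots<t_k$, its \emph{excursions} are the intervals $[0,t_1],[t_1,t_2],\ldots,[t_k,N+1]$. Every trip is an excursion, and exactly one excursion starts at each step. The \emph{span} of a trip $[s,t]$ is $[s-\Lambda,t+\Lambda]$. The span of any other excursion is the excursion itself.

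\begin{lemma}\label{lPump}
There are positive integers $P,\Lambda_1$ and spacious words $u_0,u_1,\ldots$ of deficit $\delta$ such that
\begin{enumerate}
\item[\emph{(a)}] $T(u_i)=T(u_0)+Pi$;
\item[\emph{(b)}] at most $2\#M$ excursions of $u_i$ are longer than $\Lambda_1$;
\item[\emph{(c)}] for large $i$, the span of each excursion of $u_i$ is disjoint from the spans of at least $T(u_i)/3$ trips.
\end{enumerate}
\end{lemma}

\pp Let $u_0$ be mixing and spacious of deficit $\delta$, with neutral loops $\gamma_1,\gamma_2$ of lengths $l_1,l_2$ as in the definition. To obtain $u_i$, replace $\gamma_1$ by a block of $1+il_2$ copies of itself, and $\gamma_2$ by a block of $1+il_1$ copies. The deficit does not change, and (a) holds with $P=2fl_1l_2$.

Repeating a loop replaces a segment of each itinerary by a power of this segment. This does not affect whether an earlier visit to $p$ starts a trip, or whether a later one ends a trip. So the starting steps among the first $\Lambda$ steps and the final steps among the last $\Lambda$ steps are as before, and $u_i$ is spacious.

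A token visits $p$ either in every copy of $\gamma_j$ or in none. In the latter case one of its excursions covers the whole block. All other excursions have bounded length, which gives (b).

Every token visits $p$ between the two blocks, so each excursion misses one of them. At least $Pi/2$ trips end in that block. At most $\#M$ of them start before it, and so all but a bounded number have their spans inside it. This gives (c).\bx

\begin{lemma}\label{lColor}
There is $d_0$ with the following property. If $d\ge d_0$, $i$ is large and $d$ divides $T(u_i)$, then the excursions of $u_i$ can be colored with $d$ colors so that
\begin{enumerate}
\item[\emph{(a)}] different excursions of the same color have disjoint spans;
\item[\emph{(b)}] each color is given to exactly $T(u_i)/d$ trips;
\item[\emph{(c)}] for each step there is a color none of whose spans contains this step.
\end{enumerate}
\end{lemma}

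\pp Call an excursion \emph{short} if its length is at most $\Lambda_1$, and \emph{long} otherwise. There is $\Delta$, independent of $i$, such that the span of a short excursion meets the spans of at most $\Delta$ short excursions, including itself. Take $d_0>3(4\#M+\Delta)+\Lambda_1+2\Lambda$, and put $k=T(u_i)/d$.

Treat the long excursions one by one. Give each a color of its own. Then add uncolored short trips to this color, observing (a), until it has $k$ trips. This is possible: Lemma \ref{lPump}(c) offers at least $dk/3$ trips, of which at most $2\#M$ are long, at most $2k\#M$ are already colored, and at most $k\Delta$ are excluded by the short trips of the current color.

There remain $d'\ge d-2\#M$ unused colors and $d'k$ uncolored trips, all short. List these trips by starting step and assign the $d'$ colors cyclically. Property (a) holds because $d'>\Lambda_1+2\Lambda$. Since $d'>\Delta$, the remaining excursions can be colored one at a time with the same $d'$ colors. Finally, a step lies in at most $\Delta+2\#M<d$ spans, which gives (c).\bx

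We now fix $d\ge\max(d_0,\#M+3)$ with $d\equiv-T(u_0)\pmod P$. For every sufficiently large multiple $n$ of $P$, one of the words $u_i$ has exactly $d(n-1)$ trips, and Lemma \ref{lColor} applies to it. The length of this word is
\begin{equation}\label{eN}
N(n)=\frac{d(n-1)+\delta}{f}.
\end{equation}

\section{Two families of groups}\label{s2}

\subsection{Definition of the groups}

Let $D\ge4$ be an even multiple of $P$. Its value will be chosen in Subsection \ref{ssConst}. Nothing in Section \ref{s1} depends on $D$.

Let $Y=M\sqcup Z$ be a set of $d$ points, and mark three different points $p^*,o,o'\in Z$. The groups
$$
A_1=A\times\Sym(Z)\times\Z_2,\qquad F_1=F\times\langle(p\ p^*)\rangle
$$
act on $Y\times\Z_2$. The factor $\Z_2$ translates the second coordinate, and the other factors act on $Y$. Notice that $F_1$ fixes $z,o,o'$. Let $A_2$ and $F_2$ be the groups of order two acting on $\Z_D$ by $y\mapsto1-y$ and $y\mapsto-y$, respectively. Then $F_2$ fixes $0$ and $D/2$. Put
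$$
W=F_2\times A_1\times F_1\times A_2,\qquad Q_1=F_1\times A_2\times W,\qquad Q_2=F_2\times A_1\times Q_1.
$$
Grouping the factors, we also have $Q_2=W\times W$.

Consider the sets of infinite sequences $X_1=Y\times\Z_2\times X_2$ and $X_2=\Z_D\times X_1$, whose terms lie alternately in $Y\times\Z_2$ and $\Z_D$. The group $A_i$ acts on $X_i$ by changing the first term. The actions of $Q_i$ on $X_i$ are defined by simultaneous recursion. An element $(\vp,a,w)\in Q_1$ acts by
$$
(y,\sigma,x)\mapsto(y\vp,\sigma,xh_y),\qquad h_z=a,\quad h_o=(w,1)\in Q_2,\quad h_{o'}=(1,w)\in Q_2,
$$
and an element $(\vp,a,v)\in F_2\times A_1\times Q_1=Q_2$ acts by
$$
(y,x)\mapsto(y\vp,xh_y),\qquad h_{D/2}=a,\quad h_0=v.
$$
In both formulas $h_y=1$ for all other $y$. These are actions of the direct products, because $\vp$ fixes the points at which $h_y$ may be nontrivial. The group $Q_i$ fixes the sequence $\xi_i$, where $\xi_1=(o,0,\xi_2)$ and $\xi_2=(0,\xi_1)$.

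Let $C$ be a finite abelian group of order $q$, the group of \emph{lamps}. Let $A_i$ and $Q_i$ act on the first coordinate of $X_i\times C$. Let $C$ act by translations on $\{\xi_i\}\times C$ and trivially elsewhere. It commutes with $Q_i$, so $V_i=Q_i\times C$ acts as well.

\begin{definition}
For $i=1,2$, we denote by $G_i(C)$ the group of permutations of $X_i\times C$ generated by $A_i$ and $V_i$. We write $B_i(N)$ for the set of values of all words of length $N$ in $(A_i,V_i)$, and $b_i(N,q)=\#B_i(N)$.
\end{definition}

The set $S=A_iV_iA_i$ is finite and symmetric, contains $1$, and satisfies $S^N=B_i(N)$ for $N\ge1$. So $b_i(N,q)$, $N\ge 1$, is an ordinary growth function of $G_i(C)$.

An element of $G_i(C)$ has the form $(x,c)\mapsto(xh,c+\eta(x))$, and we write it as $(h,\eta)$. The \emph{site} of step $t$ of a word is the point of $X_i$ which is at $\xi_i$ at this step. Let $c_t\in C$ be the lamp coordinate of the $t$-th letter from $V_i$. Then $\eta(x)$ is the sum of the $c_t$ over the steps with site $x$. When the $c_t$ vary, $\eta$ runs through all functions supported on the set of sites. In particular, $\#B_i(N)$ depends on $C$ only through $q$.

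Below, $K\ge1$ denotes constants which may vary from line to line and may depend on the track, $d$ and $D$. They never depend on $q$ or on the lengths of words.

\subsection{Sections and syllables}

Let $(h,\eta)\in G_2(C)$. We can write $(y,x)h=(y\pi,xh_y)$. The \emph{section} at $y\in\Z_D$ is the pair $(h_y,\eta(y,\cdot))$. For $(h,\eta)\in G_1(C)$ we can write $(y,\sigma,x)h=(y\pi,\sigma+\tau,xh_y)$, where $\tau$ is a constant and $h_y$ does not depend on $\sigma$. The section at $y\in Y$ is the pair $(h_y,\eta_y)$, where
$$
\eta_y(x)=\bigl(\eta(y,0,x),\,\eta(y,1,x)\bigr)\in C\times C.
$$
In both cases at most $K$ elements have the same tuple of sections.

The sections of the value of a word are computed as follows. We call the points $y$, followed along the word, \emph{items}. The section at $y$ is the product of the letters that $y$ \emph{receives}, according to these rules.

In $G_2(C)$, let the letter at step $t$ be $(\vp,a,v,c)$. The item at $D/2$ receives $a\in A_1$, and the item at $0$ receives $(v,c)\in V_1$. So the sections lie in $G_1(C)$.

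In $G_1(C)$, let the letter at step $t$ be $(\vp,a,w,c)$. The \emph{slot} of this step is the sum of the $\Z_2$-coordinates of $a_0,\ldots,a_{t-1}$. The item at $z$ receives $a\in A_2$. The item at $o'$ receives $(1,w)\in Q_2$. The item at $o$ receives $(w,1)\in Q_2$, together with the lamp $(c,0)$ if the slot is $0$, or $(0,c)$ if the slot is $1$. So the sections lie in $G_2(C\times C)$.

A \emph{syllable} of an item is a maximal nonempty set of its visits to $0$ not separated by a visit to $D/2$ in the first case. In the second case it is a maximal nonempty set of its visits to $\{o,o'\}$ not separated by a visit to $z$. Multiplying the letters within each syllable, we see that the section of an item with $m$ syllables is the value of a word of length $m$.

\section{Recursive estimates for the growth functions}\label{s3}

\subsection{The function $b_2$}

\begin{lemma}\label{lRot}
For $n\ge0$ and $0\le i\le D$,
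$$
b_2(Dn+i,q)\le K\,b_1(n,q)^{D-i}\,b_1(n+1,q)^i.
$$
For $n\ge1$, we have $b_2(Dn,q)\ge K^{-1}b_1(n,q)^D$.
\end{lemma}

\pp From one step to the next, the distance from an item to $0$ in the cycle $\Z_D$ changes by at most one. Hence successive syllables of an item are at least $D$ steps apart. In a word of length $Dn+i$, an item thus has at most $n+1$ syllables. It can have $n+1$ only if it is at $0$ at one of the first $i$ steps, and there are at most $i$ such items. This proves the upper bound.

Now take words of length $Dn$ in which all letters from $A_2$ and all $F_2$-coordinates are nontrivial. Every item advances by $1$ from each step to the next. It visits $0$ exactly $n$ times, with one visit to $D/2$ between any two successive ones. The letters received at different visits can be chosen independently. So the sections can be arbitrary elements of $V_1(A_1V_1)^{n-1}$, a set of at least $b_1(n,q)/(\#A_1)^2$ elements.\bx

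\subsection{A lower bound for $b_1$}

A word in $(A_1,V_1)$ projects to a word $u$ in $(A,F)$. An item located in $M$ moves together with a token of $u$, and we call it the \emph{rider} of this token. A token can change its rider only when it visits $p$, by means of the transposition $(p\ p^*)$. So every excursion has a single rider.

\begin{lemma}\label{lLow}
For all multiples $n$ of $P$ exceeding a bound independent of $D$,
$$
b_1(N(n),q)\ge K^{-1}\,b_2(n,q^2)^d.
$$
\end{lemma}

\pp Take the word $u_i$ of length $N=N(n)$, colored as in Lemma \ref{lColor}. Each color has $n-1$ trips.

\textbf{Step 1. Reserving steps.} Let each trip $[s,t]$ request steps in the window $[s-\Lambda,s-1]\cap[1,N]$: two if $s\le\Lambda$, and three otherwise. Let it also request two steps in the window $[t+1,t+\Lambda]\cap[1,N]$. We claim that all requests can be met by different steps.

By Hall's theorem, it suffices to check that for each interval $J$ of steps at most $\#J$ requests have their windows in $J$. If $\#J\ge\Lambda$, there are at most $5\#J/20$ such requests, by Lemma \ref{lTrack}(b). If $\#J<\Lambda$, then the windows in $J$ all have the form $[1,s-1]$ with $s\le\Lambda$, or all have the form $[t+1,N]$. If there are $k$ of them, they carry $2k$ requests, and $\#J\ge2k$ because $u_i$ is spacious.

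\textbf{Step 2. Moving the items.} The excursions starting at $0$ have different colors. So we can identify the colors with the items in such a way that the first excursion of each token $m\in M$ has color $m$. We build a word projecting to $u_i$ in which $(p\ p^*)$ is applied at every step, and every excursion is ridden by its color.

Suppose this has been achieved before step $t$. The items in $M$ at step $t$ are the colors of the excursions $[s,t']$ with $s<t\le t'$. By Lemma \ref{lColor}(a), the color of the excursion starting at $t$ is not among them. So this item is in $Z$, and we place it at $p^*$, using the $\Sym(Z)$-coordinate of $a_{t-1}$.

Suppose that $t$ is reserved for a trip of color $y$. Then $t$ lies in no excursion of color $y$. So $y$ is also in $Z$ and is not needed at $p^*$. Lemma \ref{lColor}(c) provides a third item in $Z$, none of whose spans contains $t$; call it the \emph{spare} item. We may place $y$ at either of $o,o'$ and the spare item at the other. We may also choose the slot freely.

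\textbf{Step 3. Choosing the letters.} For each $y\in Y$ prescribe an element
$$
g_y=v_1a'_1v_2\cdots a'_{n-1}v_n\in G_2(C\times C),\qquad a'_j\in A_2,\quad v_j=(w_j,w_j',c_j,c_j')\in W\times W\times C\times C.
$$
Let $\tau_1,\ldots,\tau_{n-1}$ be the trips of $y$, in order. At one of its visits to $z$ during $\tau_j$, let $y$ receive $a'_j$. For $j<n$ the steps reserved before $\tau_j$ will serve for $v_j$, and those reserved after $\tau_{n-1}$ will serve for $v_n$. At two of these steps place $y$ at $o$, with slots $0$ and $1$, and take the lamp coordinates $c_j$ and $c'_j$.

If $1<j<n$, then $\tau_j$ starts after step $\Lambda$, so a third step is reserved. At that step place $y$ at $o'$. Choose the $W$-coordinates at this step and at one of the other two so that the product of all elements of $Q_2$ received by $y$ since $a'_{j-1}$ becomes $(w_j,w_j')$. The choices for all items are made in the order of the steps. All coordinates in $A_2$, $W$ and $C$ not yet specified are trivial.

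Each choice of a $W$-coordinate also sends an unwanted element of $Q_2$ to the spare item. An item receives such elements only outside its spans. Those received between the spans of $\tau_{j-1}$ and $\tau_j$ precede the steps serving for $v_j$, and so they are corrected. Since $Q_2$ commutes with the lamps, the others multiply $g_y$ on the left and on the right by elements of $Q_2$.

Thus the section at each $y$ lies in $Q_2g_yQ_2$. At least $b_2(n,q^2)/(\#A_2\,\#Q_2)^2$ different double cosets can be prescribed for each $y$, independently, and the lemma follows.\bx

\subsection{An upper bound for $b_1$}

Consider any word of length $N$ in $(A_1,V_1)$, and let $m'_y$ be the number of syllables of the item $y$. A syllable is \emph{full} if it includes visits to $o$ with both slots. An item with $m'_y\ge1$ is \emph{light} if its first or its last syllable is not full. Let $L$ be the number of light items.

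\begin{lemma}\label{lSyl}
We always have $\sum_y(m'_y-1)\le fN+\kappa$. If $m'_y>2\Lambda_0$ for all $y$, then
$$
\sum_y(m'_y-1)\le fN-\delta+L/5.
$$
\end{lemma}

\pp Let $u$ be the projected word and $T=T(u)$. Between two successive syllables an item goes from $Z$ to $z$ and back, so it rides a trip. Select one such trip for each pair of successive syllables of each item. The selected trips are different, and their number $T'$ satisfies $\sum(m'_y-1)\le T'\le T$. The first claim now follows from (\ref{eT}).

Let all $m'_y>2\Lambda_0$. If $\df(u)\ge\delta$, then $T\le fN-\delta$, and we are done. Assume $\df(u)<\delta$. Every token visits $p$ at some step $t$ with $\Lambda_0<t\le N-\Lambda_0$, since otherwise its rider would stay in $M$ at all these steps and have at most $2\Lambda_0$ syllables. By Lemma \ref{lMix}, $u$ is mixing.

We claim that padding $u$ by $k=2(L+T-T')$ makes it spacious. Let $s$ be the $i$-th smallest starting step in $u$. We may assume $s<\Lambda$. By Lemma \ref{lTrack}(a), the first $i$ trips are all in progress at step $\Lambda$, so they have different riders. At least $i-k/2$ of them are selected trips whose riders are not light. Each of these riders completed its first syllable before step $s$, and so visited $o$ twice before step $s$. Hence $s+k>2i$. The argument for final steps is symmetric.

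By the definition of $\delta$, and since $4f\le1/5$,
$$
\delta\le\df(u)+2fk=fN-T+4f(L+T-T')\le fN-T'+L/5.
$$
This is the second claim.\bx

The next lemma shows that a light item either can do without one of its syllables or has few possible sections.

\begin{lemma}\label{lLight}
Let $m\ge1$. In $G_2(C\times C)$, consider the words of length $m$ in which the lamp coordinate at the first or at the last step has a zero component. Their values lie in the union of two sets, of cardinalities at most $Kb_2(m-1,q^2)$ and $Kq^{-1}b_2(m,q^2)$.
\end{lemma}

\pp By passing to inverses, it is enough to treat the last step. If its site is also the site of an earlier step, we can transfer the last lamp to that step without changing the value. The value then lies in $B_2(m-1)Q_2A_2$.

Otherwise the value is $ga$, where $a\in A_2$ and $g=(h,\eta)\in B_2(m-1)V_2$. The last site is $\xi_2h^{-1}$, so $\eta(\xi_2h^{-1})$ has a zero component. The set $B_2(m-1)V_2\subset B_2(m)$ is a union of left cosets of the lamp group $C\times C$. On each coset $h$ is constant and $\eta(\xi_2h^{-1})$ takes every value once. So there are at most $2q^{-1}b_2(m,q^2)$ possibilities for $g$.\bx

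\begin{lemma}\label{lUp}
Put $E=\lceil\delta+\kappa\rceil$. For every $N\ge0$,
\begin{equation}\label{eUp}
b_1(N,q)\le K\sum q^{-\ell}\prod_{y\in Y}b_2(m_y,q^2).
\end{equation}
The sum is over all integers $m_y\ge0$ and $0\le\ell\le d$ such that
\begin{equation}\label{eCon}
\sum_y(m_y-1)\le fN-\delta+\ell/5+e,
\end{equation}
where $e=0$ if all $m_y>2\Lambda_0$, and $e=E$ otherwise.
\end{lemma}

\pp The section of a light item $y$ lies in one of the two sets of Lemma \ref{lLight}, with $m=m'_y$. If it lies in the first set, put $m_y=m'_y-1$. For all other items put $m_y=m'_y$, and let $\ell$ be the number of light items among them. Then $\sum m_y=\sum m'_y-(L-\ell)$, so Lemma \ref{lSyl} gives (\ref{eCon}). Once the numbers $m_y$ and the kinds of all items are specified, there are at most $Kq^{-\ell}\prod b_2(m_y,q^2)$ tuples of sections. There are at most $3^d$ ways to specify the kinds.\bx

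\begin{proposition}\label{pSub}
Every group $G_2(C)$ has subexponential growth.
\end{proposition}

\pp The limits $\omega_i(q)=\lim_N N^{-1}\log b_i(N,q)$ exist by submultiplicativity. Lemma \ref{lRot} gives $\omega_2(q)\le\omega_1(q)$. The sum (\ref{eUp}) has polynomially many terms, each with $\sum m_y\le fN+K$, so $\omega_1(q)\le f\omega_2(q^2)$. Also, $\omega_2(q)\le\log b_2(1,q)\le K+\log q$. Hence for every $k$
$$
\omega_2(q)\le f^k\omega_2(q^{2^k})\le f^k(K+2^k\log q).
$$
The right side tends to $0$, since $f\le1/20$.\bx

\section{Corners of the growth functions}\label{s4}

\subsection{Choice of constants and the first corner}\label{ssConst}

Put $\theta=1/(4(\kappa+d))$ and $\beta=\theta/7$. Define $\alpha$ by
\begin{equation}\label{eAl}
D^{1-\alpha}f^{\alpha}=3/4.
\end{equation}
Then $\alpha<1$, and $\alpha\to1$ as $D\to\infty$. We fix $D>2\Lambda_0$, an even multiple of $P$, so large that Lemma \ref{lLow} applies to all positive multiples of $D$, and
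\begin{equation}\label{eD}
\alpha\ge\frac12,\qquad d^{1-\alpha}\le\frac98,\qquad E\le\frac{\beta}{100}\sqrt{D-2\Lambda_0}.
\end{equation}
Two more constants remain. The number $r$ will be large in terms of the constants already fixed, and $q_0$ will be large in terms of these and $r$. The proofs below impose finitely many such requirements. We assume $q\ge q_0$, write $\mu=\log q$, and put
$$
\psi_1(j)=\tfrac54\,r(fj)^\alpha,\qquad\chi_1(j)=\tfrac74\lceil fj\rceil^\alpha,\qquad
\psi_2(j)=rj^\alpha,\qquad\chi_2(j)=j^\alpha.
$$

\begin{definition}
An integer $n\ge1$ is a \emph{corner} of $b_i(\cdot,q)$ if there is a \emph{slope} $\lambda\in[0,\mu]$ such that
\begin{align*}
\log\frac{b_i(n+j,q)}{b_i(n,q)}&\le\lambda j+\psi_i(j)&&(j\ge1),\\
\log\frac{b_i(n-j,q)}{b_i(n,q)}&\le-\lambda j-\beta\mu\,\chi_i(j)&&(1\le j\le n).
\end{align*}
\end{definition}

\begin{lemma}\label{lBase}
There is an integer $m$ which is a corner of $b_1(\cdot,q)$ for all $q\ge q_0$.
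\end{lemma}

\pp Let $\rho(N)$ be the greatest number of different sites of a word of length $N$ in $(A_1,V_1)$. It does not depend on $q$, and
$$
q^{\rho(N)}\le b_1(N,q)\le K^{N+1}q^{\rho(N)}.
$$
The site of a step is determined by the slot, the item at $o$, and the current syllable of this item. So Lemma \ref{lSyl} gives
$$
\rho(N)\le2(fN+\kappa+d)\le N/10+1/(2\theta).
$$
Since $\rho(1)=1$, there is a largest $m\ge1$ with $\rho(m)=m$. From $\rho(N+1)\le\rho(N)+1$ we get $\rho(m+j)\le m+j-1$ for $j\ge1$. Using this for $j\le1/\theta$ and the previous estimate for $j>1/\theta$, we obtain $\rho(m+j)\le m+(1-\theta)j$ for all $j\ge1$. Also, $\rho(m-j)\le m-j$.

Take $\lambda=(1-\theta/2)\mu$. The two logarithms in the definition of a corner are at most
$$
\lambda j-\tfrac12\theta\mu j+(m+j+1)\log K\qquad\mbox{and}\qquad-\lambda j-\tfrac12\theta\mu j+(m+1)\log K.
$$
Since $\beta\chi_1(j)\le\theta j/4$, both required inequalities hold if $q_0$ is large.\bx

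\subsection{Lifting corners}

\begin{lemma}\label{lLift2}
If $n$ is a corner of $b_1(\cdot,q)$, then $Dn$ is a corner of $b_2(\cdot,q)$.
\end{lemma}

\pp We keep the slope $\lambda$. Write $J\ge1$ as $J=Dj-i$, where $j\ge1$ and $0\le i<D$. By Lemma \ref{lRot}, the concavity of $\psi_1$, and (\ref{eAl}),
\begin{align*}
\log\frac{b_2(Dn+J,q)}{b_2(Dn,q)}&\le K+\lambda J+(D-i)\psi_1(j)+i\psi_1(j-1)\\
&\le K+\lambda J+D\psi_1(J/D)=K+\lambda J+\tfrac{15}{16}\,rJ^\alpha.
\end{align*}
This is at most $\lambda J+\psi_2(J)$ if $r\ge16K$. Similarly, for $J\le Dn$,
$$
\log\frac{b_2(Dn-J,q)}{b_2(Dn,q)}\le K-\lambda J-\tfrac74\beta\mu H,\qquad H=(D-i)\lceil fj\rceil^\alpha+i\lceil f(j-1)\rceil^\alpha.
$$
If $j=1$, then $H=J\ge J^\alpha$. If $j\ge2$, then $j\le2J/D$, and by (\ref{eAl}) and (\ref{eD})
$$
H\ge f^\alpha j^{\alpha-1}J\ge f^\alpha(2J/D)^{\alpha-1}J=\tfrac34\,2^{\alpha-1}J^\alpha\ge\tfrac23J^\alpha.
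$$
So $\frac74H\ge\frac76J^\alpha$ in both cases, and it suffices to have $\beta\mu\ge6K$.\bx

\begin{lemma}\label{lLift1}
If a multiple $n$ of $D$ is a corner of $b_2(\cdot,q^2)$, then $N(n)$ is a corner of $b_1(\cdot,q)$.
\end{lemma}

\pp Let $\lambda\in[0,2\mu]$ be the given slope. The new slope will be $f\lambda\le\mu$. Fix an integer $j\ge-N(n)$, put $j_+=\max(j,0)$, and consider a term of (\ref{eUp}) for $N=N(n)+j$. Set
$$
x_+=\sum_y\max(m_y-n,0),\qquad x_-=\sum_y\max(n-m_y,0),\qquad x=x_-+\ell.
$$
By (\ref{eN}), condition (\ref{eCon}) becomes
\begin{equation}\label{eBal}
x_+-x_-\le fj+\ell/5+e.
\end{equation}
If $e\ne0$, then $x_-\ge D-2\Lambda_0$. So in all cases (\ref{eD}) gives
\begin{equation}\label{eErr}
e\le\frac{\beta}{100}\,x_-^\alpha\le\frac{x}{100}.
\end{equation}
In particular, $x_+\le fj_++2x$.

Divide the term by $b_2(n,q^2)^d$, and let $\Theta$ be the logarithm of the quotient. Since $n$ is a corner and the function $t^\alpha$ is concave and subadditive,
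$$
\Theta\le\lambda(x_+-x_-)+rd^{1-\alpha}x_+^\alpha-2\beta\mu x_-^\alpha-\mu\ell.
$$
By (\ref{eBal}) and (\ref{eErr}), the first summand is at most $f\lambda j+0.4\mu\ell+0.02\beta\mu x_-^\alpha$. The second is at most $\frac98r((fj_+)^\alpha+2x^\alpha)$. Using $2\beta\le0.6$ and $x_-^\alpha+\ell\ge x^\alpha$, we obtain
$$
\Theta\le f\lambda j+\tfrac98r(fj_+)^\alpha-(1.98\beta\mu-2.25r)\,x^\alpha.
$$
Each difference $m_y-n$ lies between $-x$ and $j_++2x$. So at most $(d+1)(1+j_+)^d(1+3x)^d$ terms have a given value of $x$. We take $q_0$ so large that
$$
\sum_{x=0}^\infty(1+3x)^d\exp\bigl(-(0.08\beta\mu-2.25r)x^\alpha\bigr)\le2.
$$
Suppose that $x\ge x_0\ge0$ for all terms. Adding the terms and using Lemma \ref{lLow} for the denominator, we get
\begin{equation}\label{eFin}
\log\frac{b_1(N(n)+j,q)}{b_1(N(n),q)}\le K+d\log(1+j_+)+f\lambda j+\tfrac98r(fj_+)^\alpha-1.9\beta\mu x_0^\alpha,
\end{equation}
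where $K$ does not depend on $r$.

For $j\ge1$ take $x_0=0$. Since $\log(1+j)\le\sqrt j\le j^\alpha$, the right side of (\ref{eFin}) is at most $f\lambda j+\psi_1(j)$, provided that $rf^\alpha\ge8(K+d)$.

Now let $j=-k$, where $k\ge1$. By (\ref{eBal}), the integer $x+e$ is at least $fk$, hence at least $\lceil fk\rceil$. By (\ref{eErr}), we may take $x_0=\lceil fk\rceil/1.01$. The right side of (\ref{eFin}) is then at most $K-f\lambda k-1.85\beta\mu\lceil fk\rceil^\alpha$. This does not exceed $-f\lambda k-\beta\mu\chi_1(k)$ if $\beta\mu\ge10K$.\bx

\subsection{Main theorem and corollaries}

With $m$ from Lemma \ref{lBase}, define
$$
n_0=Dm,\qquad n_{k+1}=D\,N(n_k).
$$
These numbers are multiples of $D$. They increase, since $N(n)\ge d(n-1)$ by Lemma \ref{lTrack}(b).

\begin{theorem}\label{tMain}
Let $C$ be a finite abelian group of order $q\ge q_0$. Then $G=G_2(C)$ is a residually finite group of intermediate growth. For its finite symmetric generating set $S=A_2V_2A_2$,
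$$
\#S^{\,n_k-j}\le q^{-\beta j^\alpha}\,\#S^{\,n_k}\qquad\mbox{for all }k\ge0\mbox{ and }1\le j<n_k.
$$
\end{theorem}

\pp We show by induction on $k$ that $n_k$ is a corner of $b_2(\cdot,q)$ for every $q\ge q_0$. For $k=0$ this follows from Lemmas \ref{lBase} and \ref{lLift2}. If it holds for $k$, then $n_k$ is a corner of $b_2(\cdot,q^2)$. By Lemmas \ref{lLift1} and \ref{lLift2}, $n_{k+1}$ is a corner of $b_2(\cdot,q)$. Since slopes are nonnegative, the stated inequality follows.

The growth is subexponential by Proposition \ref{pSub}. It is not polynomial, because $\#S^j\ge\#S^{n_k}/\#S^{n_k-j}\ge q^{\beta j^\alpha}$ whenever $n_k>j$.

Finally, truncate the sequences in $X_2$ at a fixed length, and sum $\eta$ over the sequences with a given beginning. Since $C$ is abelian, this defines a homomorphism from $G$ to a finite wreath product. Every $\eta$ has finite support, so these homomorphisms separate the elements of $G$.\bx

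\begin{corollary}\label{c1}
In the group $G$ of Theorem \ref{tMain}, the balls $S^n$ do not form a F\o lner sequence. Neither the ratio of the sizes of consecutive balls nor that of consecutive spheres has a limit. Moreover, for every $\ve>0$ there is a finite symmetric generating set $U\ni1$ of $G$ such that $\#(U^n\setminus U^{n-1})\ge(1-\ve)\,\#U^n$ for infinitely many $n$.
\end{corollary}

\pp The ratio $\#S^n/\#S^{n-1}$ is at least $q^\beta$ for $n=n_k$, while its lower limit is $1$ by subexponential growth. If the ratio of consecutive spheres had a limit, this limit would be $1$, and (\ref{e0}) would follow.

For the last claim, choose $i$ with $q^{-\beta n_i^\alpha}\le\ve$. The map $n\mapsto DN(n)$ is affine and nonconstant, with rational coefficients. So it induces a permutation of $\Z_l$ for some prime $l>n_i$. Hence there are infinitely many $k>i$ such that $n_k=l(n-1)+n_i$ for an integer $n$. With $U=S^l$, for such $n$ we have
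$$
\#U^{n-1}=\#S^{n_k-n_i}\le\ve\,\#S^{n_k}\le\ve\,\#U^n.
$$
This completes the proof.\bx

\begin{corollary}\label{c2}
Every finitely generated group $H$ of subexponential growth is a direct factor of a group of intermediate growth whose balls, for some generating set, do not form a F\o lner sequence.
\end{corollary}

\pp Let $R\ni1$ be a finite symmetric generating set of $H$. In $G\times H$ we have $(S\times R)^n=S^n\times R^n$, so the ratio of consecutive balls is at least that for $G$.\bx

\begin{corollary}\label{c3}
There is a group of intermediate growth, with a word metric and a subgroup of index two, such that the proportion of the ball of radius $n$ lying in this subgroup has no limit. In particular, the mean ergodic theorem for ball averages fails for an action of this group on two points.
\end{corollary}

\pp The symmetric set $S\times\{1\}$ generates $G\times\Z_2$. The ball of radius $n\ge1$ is the union of $S^n\times\{n\bmod2\}$ and $S^{n-1}\times\{(n-1)\bmod2\}$. The numbers $n_k$ are even, so at these radii the proportion of $G\times\{0\}$ is at least $1/(1+q^{-\beta})>1/2$. Along radii for which $\#S^n/\#S^{n-1}\to1$, it tends to $1/2$.\bx

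The proof depends on the exact lengths of words in the generators chosen above, and it says nothing about arbitrary generating sets of $G$.

\begin{problem}
Is there a group of subexponential growth whose balls fail to form a F\o lner sequence for every finite generating set?
\end{problem}

\begin{problem}
Do the balls of the first Grigorchuk group, with its standard generators, form a F\o lner sequence?
\end{problem}

\end{document}
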